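# An accelerated quasi-Newton method that is optimal for every curvature spectrum

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be convex on $\mathbb R^d$ with $\nabla^2f\preceq H$ for an unknown matrix $H$. We determine the deterministic gradient complexity of minimizing $f$, up to an absolute constant, for every $H$ and every accuracy. One accelerated quasi-Newton method attains it without knowing $H$, using only low-rank updates that cost $O(d^2)$ each. With $O(n)$ gradients it reaches error $LR^2n^{-2}e^{-n/d}$, where $L=\|H\|$ and $R$ bounds the distance to a minimizer. It also reaches error $\operatorname{tr}(H)R^2n^{-3}$ in every dimension. No continuity of the Hessian is needed. The main tool is a new deterministic cutting-plane method with optimal oracle complexity and the per-step cost of the ellipsoid method.

## 1. Introduction

Gower, Hanzely, Richtárik and Stich [1] accelerated the randomized BFGS update for inverting a fixed matrix. They also proposed an accelerated BFGS method for optimization and left its analysis open. Their proposal raises a general question: how much can a method that learns curvature through cheap matrix updates gain over Nesterov's method? We answer this question for a different accelerated BFGS scheme and prove a matching lower bound.

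### 1.1 Results

Let $f:\mathbb R^d\to\mathbb R$ be convex. An oracle call at $x$ returns $f(x)$ and a subgradient $g(x)$. We are given $x_0$, $R$ and $\varepsilon$, and $f$ has a minimizer $x^*$ with $\|x^*-x_0\|\le R$. The goal is to query an *$\varepsilon$-minimizer*, a point with $f(x)-f(x^*)\le\varepsilon$. Arithmetic is exact and includes square roots. We write $\|v\|_A^2=v^\top Av$ and $\log_+u=\max\{0,\log u\}$.

For $H\succ0$ and $\delta\ge0$, call $f$ *$(H,\delta)$-smooth* if
$$f(y)\le f(x)+\langle g,y-x\rangle+\tfrac12\|y-x\|_H^2+\delta\qquad\text{for all }x,y\text{ and }g\in\partial f(x).\tag{1}$$
When $\delta=0$ we say *$H$-smooth*. For $C^2$ functions this means $\nabla^2f\preceq H$ everywhere. The slack $\delta$, as in [17], lets us cover nonsmooth functions too.

Let $\lambda_1\ge\dots\ge\lambda_d$ be the eigenvalues of $H$. Define $N=N(H,R,\varepsilon)$ as the least integer $n\ge1$ such that
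$$\sum_{i=1}^d\log_+\frac{\lambda_iR^2}{\varepsilon n^2}\le n.\tag{2}$$
Then (2) holds for every $n\ge N$.

**Theorem 1 (upper bound).** There are an absolute constant $C$ and a deterministic algorithm, whose only inputs are $x_0,R,\varepsilon$, with the following property. Suppose $f$ is $(H,\varepsilon/(4n))$-smooth for some $H$ and some integer $n\ge N(H,R,\varepsilon)$. Then the algorithm queries an $\varepsilon$-minimizer within $Cn$ oracle calls and $Cnd\min\{d,n\}$ arithmetic operations. In particular, $CN$ calls suffice for every $H$-smooth $f$.

**Theorem 2 (lower bound).** Fix any $H,x_0,R,\varepsilon$ and any deterministic algorithm, which may know $H$. There is an $H$-smooth convex function, with a minimizer within distance $R$ of $x_0$, on which the algorithm needs at least $N/16$ calls to query an $\varepsilon$-minimizer.

**Theorem 3 (cutting planes).** Let a convex set $K\subseteq B(0,R)\subset\mathbb R^d$ be given by a separation oracle and contain a ball of radius $\rho$. A deterministic algorithm finds a point of $K$ in
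$$O\big(\min\{d\log(2R/\rho),\ R^2/\rho^2\}\big)$$
steps. Each step uses at most one oracle call, one rank-one matrix update and $O(d^2)$ arithmetic operations.

The single algorithm of Theorem 1 satisfies all of the following bounds.

| Assumption | Oracle calls, up to multiplicative and additive constants |
|---|---|
| $H=LI$ | $\min\{\sqrt{LR^2/\varepsilon},\ d\log(e+LR^2/(\varepsilon d^2))\}$ |
| any $H$, any $0\le k<d$ | $\sum_{i\le k}\log_+(\lambda_iR^2/\varepsilon)+\sqrt{\lambda_{k+1}R^2/\varepsilon}$ |
| any $H$ | $(\operatorname{tr}(H)R^2/\varepsilon)^{1/3}$ |
| $f$ is $G$-Lipschitz, possibly nonsmooth | $\min\{G^2R^2/\varepsilon^2,\ d\log(e+G^2R^2/(\varepsilon^2d))\}$ |

The first three rows follow by substitution in (2), using $\log_+u\le u$ for the third. For $H=LI$, condition (2) is exactly $\varepsilon\ge LR^2n^{-2}e^{-n/d}$. For the last row, a $G$-Lipschitz convex function is $((2G^2/\delta)I,\delta)$-smooth for every $\delta>0$, and we take $\delta=\varepsilon/(4n)$. A singular $H$ is also allowed in Theorem 1, since raising its zero eigenvalues to $\varepsilon/R^2$ does not change $N$.

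For example, the average logistic loss on data of norm at most one has $\operatorname{tr}H\le1/4$. It is minimized with $O(1+(R^2/\varepsilon)^{1/3})$ black-box gradients in any dimension.

### 1.2 Previous results

**Quasi-Newton methods.** Nesterov's method [2] has error $O(LR^2/n^2)$ after $n$ gradients. Assuming also a Lipschitz Hessian, and with problem constants fixed, Jiang and Mokhtari [3] obtained $O(\min\{n^{-2},\sqrt{d\log n}\,n^{-5/2}\})$. Mokhtari and Patitucci [4] improved this to $O(\min\{n^{-2},dn^{-3}\})$.

They note that, for dense convex problems, none of the curvature-based bounds they survey beats the better of Nesterov's method and cutting planes by more than logarithmic factors. Theorem 1 replaces their gain $d/n$ by $e^{-\Omega(n/d)}$ and removes the Lipschitz Hessian assumption. For decaying spectra it beats both benchmarks by polynomial factors.

Bubeck and Lee [5] combined BFGS with volumetric centers experimentally. For a steepest-descent variant with condition number $\kappa$, they proved a linear rate governed by $\min\{\kappa,d\log\kappa\}$ and asked about acceleration.

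**Spectral bounds.** For quadratics, bounds like the second row of the table are classical for conjugate gradients [6]. Liu et al. [7] obtained a cube-root bound for least squares under a trace assumption. Their extensions to general functions use a Lipschitz Hessian. Rates faster than $n^{-2}$ were recently obtained in known $\ell_p/\ell_q$ geometries [8, 9]. Here the function is not quadratic, the geometry is arbitrary and unknown, and no logarithmic gap remains.

**Cutting planes.** The ellipsoid method needs $O(d^2\log(R/\rho))$ calls at cost $O(d^2)$ each. Vaidya's deterministic method [11] needs $O(d\log(dR/\rho))$ calls, each at the cost of a matrix multiplication. Following Lee, Sidford and Wong [12], Jiang, Lee, Song and Wong [13] reduced the amortized cost to $O(d^2)$, using randomization and fast rectangular matrix multiplication. To my knowledge, Theorem 3 is the first such bound that uses neither.

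**Scope.** We do not analyze classical BFGS or Algorithm 3 of [1]. Our constants are large and unoptimized, and we make no claim about practical speed or bit complexity. The sparse-Hessian and superlinear bounds of [4] use additional assumptions and are not implied by ours.

### 1.3 Outline

A cutting-plane *engine* proposes points (Section 2). BFGS steps show that the gradients are small in a metric of small determinant (Section 3). A momentum step connects the two (Section 4). Section 5 proves the lower bound.

We will use the following consequence of the matrix determinant lemma, valid for $A\succ0$:
$$\log\det\Big(A+\sum_lw_lw_l^\top\Big)\le\log\det A+\sum_l\log\big(1+\|w_l\|_{A^{-1}}^2\big).\tag{3}$$

## 2. The engine

The log-determinant potential and the removal of cuts with small leverage are inspired by Vaidya [11]. Postponing rank-one rescalings goes back to Karmarkar [14]. Our engine never computes a center. Instead, one potential pays for both oracle calls and matrix updates.

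### 2.1 Definition

The engine works in $\mathbb R^D$. It issues vectors $\xi$ and receives *answers* $a\ne0$ with $\langle a,\xi\rangle\le0$.

Its state is a vector $p$, initially zero, and four lists $\mathcal L_1,\dots,\mathcal L_4$, initially empty. Each list entry is a pair $(b_i,r_i)\in\mathbb R^D\times\mathbb R$. Put
$$M_k=I+\sum_{i\in\mathcal L_k}b_ib_i^\top,\qquad \sigma_i=b_i^\top M_k^{-1}b_i\in(0,1)\quad(i\in\mathcal L_k).$$
A *step* performs the first applicable operation below.

1. **Refresh.** If some $|r_i|>1/16$, choose $j$ with $|r_j|$ largest. Replace $(b_j,r_j)$ by $((1+r_j)b_j,0)$.
2. **Drop.** If some $\sigma_j<1/200$, delete that entry.
3. **Insert.** Issue
$$\xi=\sum_{k=1}^4M_k^{-1}\Big(\frac p2+\sum_{i\in\mathcal L_k}(\sigma_i-2r_i)b_i\Big)$$
and receive an answer $a$. Choose $k^*$ maximizing $\|a\|_{M_k^{-1}}$, and set
$$b=\frac{a}{4\|a\|_{M_{k^*}^{-1}}},\qquad v_k=\tfrac14M_k^{-1}b\quad(k=1,\dots,4).$$
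For every $k$ and $i\in\mathcal L_k$, subtract $\langle b_i,v_k\rangle$ from $r_i$. Add $\sum_kv_k$ to $p$. Finally, append $(b,0)$ to $\mathcal L_{k^*}$.

The potential is
$$\Psi=\frac12\sum_k\log\det M_k+\sum_i(\sigma_ir_i-r_i^2)-\frac14\|p\|^2.$$

Informally, $b_i$ has weight $1+r_i$ in $p$, while the matrices use the outdated weight $1$. The term $\sigma_ir_i$ corrects this to first order, and $-r_i^2$ is a deposit that is recovered at a refresh. An insertion changes the old weights to offset the new cut. Spreading this change over four lists divides its quadratic cost by four, which makes the cost smaller than the gain in log-determinant.

### 2.2 Analysis

Suppose $M=M_k$ becomes $M+\theta bb^\top\succ0$, and let $\sigma=b^\top M^{-1}b$. Then $\log\det M$ changes by $\log(1+\theta\sigma)$. By the Sherman–Morrison formula, the score $\sigma_i$ of an unchanged vector in this list changes by
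$$-\frac{\theta\,(b_i^\top M^{-1}b)^2}{1+\theta\sigma},\qquad\text{where}\qquad\sum_{i\in\mathcal L_k}(b_i^\top M^{-1}b)^2\le\sigma.\tag{4}$$
The inequality holds because $\sum_{i\in\mathcal L_k}b_ib_i^\top\preceq M$. If $b=b_j$ belongs to the list, the sum over $i\ne j$ is therefore at most $\sigma(1-\sigma)$.

**Lemma 4.** At all times $|r_i|\le1/8$, and $p-\sum_i(1+r_i)b_i$ is a nonnegative combination of the answers received. Each step costs $O(D^2)$ operations.

*Proof.* Before an insertion, all $|r_i|\le1/16$. Also $|\langle b_i,v_k\rangle|\le\|v_k\|_{M_k}\le1/16$. This proves the first claim.

An insertion changes $\sum_i(1+r_i)b_i$ by $b-\sum_k(M_k-I)v_k=\sum_kv_k$, which equals the change in $p$. A refresh changes neither vector. A drop adds $(1+r_j)b_j$, a positive multiple of an answer, to their difference. This proves the second claim.

Since $\sum_{i\in\mathcal L_k}\sigma_i=\operatorname{tr}(I-M_k^{-1})\le D$, each list has at most $200D$ entries before an insertion. Each step changes one $M_k$ by rank one. We maintain its inverse by Sherman–Morrison and the scores by (4), computing the score of a new or rescaled vector directly. ∎

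**Lemma 5.** After $J$ steps, $\Psi\ge J/5000$.

*Proof.* Initially $\Psi=0$. We examine each operation.

*Insert.* First update the $r_i$ and $p$, keeping the matrices fixed. The change in $\Psi$ is exactly
$$-\tfrac14\langle b,\xi\rangle-\sum_k\sum_{i\in\mathcal L_k}\langle b_i,v_k\rangle^2-\tfrac14\Big\|\sum_kv_k\Big\|^2.$$
We have $\langle b,\xi\rangle\le0$ and $\frac14\|\sum_kv_k\|^2\le\sum_k\|v_k\|^2$. So the change is at least $-\sum_k\|v_k\|_{M_k}^2\ge-1/64$.

Next append $(b,0)$. The determinant term gains $\frac12\log\frac{17}{16}$. By (4), the absolute changes of the old scores sum to at most $1/16$, which costs at most $1/128$. The total gain is at least
$$\tfrac12\log\tfrac{17}{16}-\tfrac1{64}-\tfrac1{128}>\tfrac1{150}.$$

*Refresh.* Write $r=r_j$, $\sigma=\sigma_j$ and $\theta=(1+r)^2-1$. Concavity of the logarithm and $|r|\le1/8$ give
$$\tfrac12\log(1+\theta\sigma)\ge\sigma\log(1+r)\ge\sigma r-\tfrac47\sigma r^2,\qquad \frac{|\theta|}{1+\theta\sigma}\le\tfrac52|r|.$$
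The term $\sigma r-r^2$ becomes zero. All other entries have $|r_i|\le|r|$, so by (4) their terms lose at most $\frac52\sigma(1-\sigma)r^2$ in total. The gain is at least
$$r^2\Big(1-\tfrac47\sigma-\tfrac52\sigma(1-\sigma)\Big)\ge\tfrac{111}{1960}\,r^2>\tfrac1{5000}.$$
Here we minimized the quadratic in $\sigma$ and used $|r|>1/16$.

*Drop.* Apply (4) with $\theta=-1$ and $\sigma=\sigma_j<1/200$. The change is at least
$$\tfrac12\log(1-\sigma)-\tfrac\sigma8-\tfrac\sigma8\ge-\sigma>-\tfrac1{200}.$$

Pair each drop with the insertion of the same entry. Each pair gains at least $1/600$, and the lemma follows. ∎

**Proposition 6.** Suppose the engine has completed $J$ steps with answers $a_1,a_2,\dots$. Let $\|u\|\le1$ and $\langle a_t,u\rangle>0$ for all $t$. Then for every $W\succeq I$ and $s>0$,
$$\frac J{5000}\le3\log\det W+s^2+\frac32\sum_t\log_+\frac{\|a_t\|_{W^{-1}}}{s\langle a_t,u\rangle}.$$

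*Proof.* We have $\sigma_ir_i-r_i^2\le\sigma_i/4$ and $\operatorname{tr}(I-M_k^{-1})\le\log\det M_k$. Also $-\frac14\|p\|^2\le s^2-s\|p\|$. Hence
$$\Psi\le\tfrac34\sum_k\log\det M_k+s^2-s\|p\|.$$
Put $y_i=\langle b_i,u\rangle>0$ and $\kappa_i=\|b_i\|_{W^{-1}}/y_i$. Lemma 4 gives $\|p\|\ge\langle p,u\rangle\ge\frac78\sum_iy_i$. Using $I\preceq W$, (3), and $\log(1+x^2)\le x$ for $x\ge0$,
$$\sum_k\log\det M_k\le4\log\det W+\sum_i\log(1+\kappa_i^2y_i^2)\le4\log\det W+\sum_i\Big(2\log_+\frac{\kappa_i}s+sy_i\Big).$$
In the resulting bound on $\Psi$, the coefficient of $\sum_iy_i$ is $(\frac34-\frac78)s<0$, so we may discard that sum. Different entries are positive multiples of answers from different insertions, and $\kappa_i$ is invariant under positive scaling. Lemma 5 completes the proof. ∎

The parameters $u,W,s$ appear only in the analysis. They may be chosen after the run, which is why the method adapts to an unknown $H$.

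### 2.3 Affine cuts

Take $D=d+1$, write $\xi=(\xi',\xi_{d+1})$, and let $\mathbf e$ be the last unit vector. If $\xi_{d+1}\le0$, we answer $\mathbf e$ automatically. Otherwise the engine *proposes* $z=\xi'/\xi_{d+1}\in\mathbb R^d$ and waits for a *cut* $g\ne0$. We then answer $a=(-g,\langle g,z\rangle)$, which satisfies $\langle a,\xi\rangle=0$.

**Corollary 7.** Suppose the engine has completed $J$ steps and received cuts $g_t$ at proposals $z_t$. Let $\|x^*\|\le1$, and suppose $\mu_t:=\langle g_t,z_t-x^*\rangle>0$ for all $t$. Then for every $d\times d$ matrix $Q\succeq I$ and every $s\ge1$,
$$J\le C_1\Big(\log\det Q+s^2+\sum_t\log_+\frac{\|g_t\|_{Q^{-1}}}{s\mu_t}\Big),\qquad C_1=80000.$$

*Proof.* Define $Vg=(g,-\langle g,x^*\rangle)$, so $\|V\|^2\le2$. Set $u=(x^*,1)/\sqrt2$ and $W=I+V(Q-I)V^\top$. Then
$$\det W=\det\big(I+(Q-I)^{1/2}V^\top V(Q-I)^{1/2}\big)\le\det(2Q-I)\le(\det Q)^2.$$
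Since $I\succeq\frac12VV^\top$, we have $W\succeq\frac12VQV^\top$. Thus $\|Vg\|_{W^{-1}}\le\sqrt2\|g\|_{Q^{-1}}$.

The answer for the cut $g_t$ is $a=-Vg_t+\mu_t\mathbf e$, and $\langle a,u\rangle=\mu_t/\sqrt2$. Hence
$$\frac{\|a\|_{W^{-1}}}{\langle a,u\rangle}\le\sqrt2+\frac{2\|g_t\|_{Q^{-1}}}{\mu_t}\le4s\max\Big\{1,\frac{\|g_t\|_{Q^{-1}}}{s\mu_t}\Big\}.$$
For an automatic answer this ratio is at most $\sqrt2$. Apply Proposition 6 with $4s$ in place of $s$. ∎

**Proof of Theorem 3.** Scale to $R=1$ and let $B(x^*,\rho)\subseteq K$. For a proposal $z\notin K$, the oracle supplies $g\ne0$ with $\langle g,z-x\rangle\ge0$ for all $x\in K$. Use $g$ as the cut. Then $\langle g,z-x^*\rangle\ge\rho\|g\|$. The sum in Corollary 7 vanishes for both $(Q,s)=(\rho^{-2}I,1)$ and $(Q,s)=(I,1/\rho)$. These choices give the two bounds, and Lemma 4 gives the cost. ∎

## 3. BFGS descent

From now on we replace $f$ by $x\mapsto f(x_0+Rx)/\varepsilon$. This replaces $H$ by $R^2H/\varepsilon$ and $\delta$ by $\delta/\varepsilon$, and leaves $N$ unchanged. So we may assume $x_0=0$ and $R=\varepsilon=1$.

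A run of the method has a parameter $T\in\{1,2,4,\dots\}$. Call $T$ *good* if, for some $H$,
$$f\text{ is }\big(H,\tfrac1{2T}\big)\text{-smooth}\qquad\text{and}\qquad\sum_i\log_+(\lambda_i/T^2)\le T.\tag{5}$$
The run keeps a matrix $B$, initially $4T^2I$, which persists across calls to the following procedure.

**Descent$(y)$.** Let $g=g(y)$ and repeat:

1. Set $h=-\frac14B^{-1}g$ and $\zeta=g(y+h)-g$.
2. If $\langle\zeta,h\rangle\le2\|h\|_B^2+1/T$, return $y^+=y+h$.
3. Otherwise perform the BFGS update
$$B\leftarrow B-\frac{Bhh^\top B}{h^\top Bh}+\frac{\zeta\zeta^\top}{\langle\zeta,h\rangle}.$$

We use three standard facts about this update when $\langle\zeta,h\rangle>0$. It preserves positive definiteness. It multiplies $\det B$ by $\langle\zeta,h\rangle/\|h\|_B^2$. It can be applied to $B^{-1}$ in $O(d^2)$ operations. Determinant arguments for BFGS go back to Powell [15].

**Lemma 8.** If $T$ is good, a run performs at most $4T$ BFGS updates. At any time there is $Q\succeq I$ with $\log\det Q\le3T$ such that every call to Descent completed so far satisfies
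$$\|g(y)\|_{Q^{-1}}^2\le32T^2\big(f(y)-f(y^+)+1/T\big).\tag{6}$$

*Proof.* Let $g\in\partial f(x)$, $g'\in\partial f(x')$ and $\zeta=g'-g$. Bound $f(x'-H^{-1}\zeta)$ from below by convexity at $x$, and from above by (1) at $x'$. This gives
$$\tfrac12\|\zeta\|_{H^{-1}}^2\le f(x')-f(x)-\langle g,x'-x\rangle+\tfrac1{2T}.$$
Adding the same inequality with $x$ and $x'$ exchanged yields $\|\zeta\|_{H^{-1}}^2\le\langle\zeta,x'-x\rangle+1/T$. At an update we have $\langle\zeta,h\rangle>1/T$. So $w=\zeta/\sqrt{\langle\zeta,h\rangle}$ satisfies $\|w\|_{H^{-1}}^2\le2$.

Suppose there have been $j$ updates, with vectors $w_1,\dots,w_j$. Put
$$Q=I+\frac1{4T^2}\sum_{l\le j}w_lw_l^\top.$$
Every matrix $B$ so far satisfies $B\preceq4T^2Q$. Each update at least doubles $\det B$, so $\log\det Q\ge j\log2$.

Obtain $\hat H$ from $H$ by replacing each eigenvalue by $\max\{\lambda_i,T^2\}$. Then $Q\preceq T^{-2}(\hat H+\frac14\sum_lw_lw_l^\top)$. By (3) and (5),
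$$j\log2\le\log\det Q\le T+j\log\tfrac32.$$
Hence $j\le4T$ and $\log\det Q\le3T$.

When Descent returns, convexity gives
$$f(y^+)-f(y)\le\langle g+\zeta,h\rangle\le-\tfrac18\|g\|_{B^{-1}}^2+1/T.$$
Since $Q^{-1}\preceq4T^2B^{-1}$, this proves (6). ∎

## 4. The accelerated method

As in Nesterov's method and linear coupling [2, 16], we take gradients between the current point and an auxiliary point. Here the engine supplies the auxiliary point. We use two trial step lengths per iteration, which avoids the logarithmic cost of a line search.

**Run$(T)$.** Initialize the engine and $B$. Set $x_1=0$ and $\beta_1=1$. For $t=1,2,\dots$:

1. Advance the engine until it is waiting with a proposal $z$. If it is already waiting, keep that proposal.
2. Put $\beta=\beta_t$ and $\alpha=\sqrt{\beta/T}$. For $\tau\in\{\alpha,\beta\}$ compute
$$y_\tau=(1-\tau)x_t+\tau z,\qquad g_\tau=g(y_\tau),\qquad y_\tau^+=\text{Descent}(y_\tau).$$
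3. Let $x_{t+1}$ have the least value of $f$ among $x_t,y_\alpha,y_\beta,y_\alpha^+,y_\beta^+$. Put
$$c_\tau=f(y_\tau)+\langle g_\tau,z-y_\tau\rangle-f(x_{t+1}).$$
4. Distinguish three cases.
   - **(a)** If $c_\alpha\ge-\frac12$, set $\theta=0$.
   - **(b)** If $c_\alpha<-\frac12\le c_\beta$, choose $\theta\in(0,1]$ with $(1-\theta)c_\alpha+\theta c_\beta=-\frac12$.
   - **(c)** Otherwise send no cut and set $\beta_{t+1}=2\beta$.

   In cases (a) and (b), send the cut $\bar g_t=(1-\theta)g_\alpha+\theta g_\beta$ to the engine and set $\beta_{t+1}=\max\{\beta/2,1/T\}$. If $\bar g_t=0$, end the run instead.

If $\beta=1$, then $c_\beta=f(z)-f(x_{t+1})\ge0$, so case (c) cannot occur. Since $\beta$ is always a power of two, it follows that $1/T\le\alpha\le\beta\le1$ throughout. Moreover, $\beta$ starts at its maximum, doubles in case (c), and at most halves otherwise. So at least half of the first $m$ iterations fall in case (a) or (b), for every $m$.

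A *move* is an oracle call or an engine step.

**Proposition 9.** There is an absolute constant $C_3$ such that, if $T$ is good, Run$(T)$ queries a $1$-minimizer within $C_3T$ moves.

*Proof.* Let $\Delta_t=f(x_t)-f(x^*)$, a nonincreasing sequence. We may assume $\Delta_1>1$. Suppose $m\ge0$ iterations have been completed and $\Delta_{m+1}>1$. Take $Q$ from Lemma 8 at that time. Define
$$P_t=\Delta_t-\Delta_{t+1},\qquad q_t=\sqrt{\beta_tT},\qquad A_t=q_t\Delta_t^{-2/3},\qquad E_t=TP_t\Delta_t^{-4/3}.$$
In iteration $t$ we have $q_t=\beta/\alpha=\alpha T$ and $1\le q_t^2\le T$.

*Step 1: two consequences of convexity.* Fix $t\le m$ and let $\eta_\tau=f(y_\tau)-f(x_{t+1})$. The linearization of $f$ at $y_\tau$ is at most $f(x_t)$ at $x_t$, and it equals $f(x_{t+1})+c_\tau$ at $z$. Averaging with weights $1-\tau$ and $\tau$ gives
$$0\le\eta_\tau\le P_t+\tau c_\tau.\tag{7}$$
The same linearization is at most $f(x^*)$ at $x^*$, so
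$$\langle g_\tau,z-x^*\rangle\ge\Delta_{t+1}+c_\tau.\tag{8}$$

*Step 2: the quality of a cut.* In cases (a) and (b), put $\mu_t=\langle\bar g_t,z-x^*\rangle$ and $\bar\eta=(1-\theta)\eta_\alpha+\theta\eta_\beta$. By (8),
$$\mu_t\ge\Delta_{t+1}-\tfrac12\ge\tfrac12\Delta_{t+1}>\tfrac12.$$
In particular $\bar g_t\ne0$.

In case (a), let $c=\max\{c_\alpha,0\}$. Then $\bar\eta\le P_t+\alpha c$ and $\mu_t\ge\Delta_{t+1}/2+c$, so $\mu_t^2\ge2\Delta_{t+1}c$. Therefore
$$\frac{\bar\eta}{\mu_t^2}\le\frac{4P_t}{\Delta_{t+1}^2}+\frac{\alpha}{2\Delta_{t+1}}.$$

In case (b), the choice of $\theta$ and (7) give $\theta c_\beta\le-c_\alpha\le P_t/\alpha$. Using (7) again, with $c_\alpha<0$,
$$\bar\eta\le P_t+\beta\theta c_\beta\le(1+q_t)P_t\le2q_tP_t.$$

So in both cases
$$\frac{T\bar\eta+1}{\mu_t^2}\le\frac{8q_tTP_t}{\Delta_{t+1}^2}+\frac{q_t}{2\Delta_{t+1}}+4\le\Big(\frac{\Delta_t}{\Delta_{t+1}}\Big)^2\big(8A_tE_t+A_t+4\big).$$
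The last factor is at most $4(1+A_t+E_t)^2$. By (6), the inequality $f(y_\tau^+)\ge f(x_{t+1})$, and convexity of the squared norm, $\|\bar g_t\|_{Q^{-1}}^2\le32T(T\bar\eta+1)$. Hence
$$\frac{\|\bar g_t\|_{Q^{-1}}}{\mu_t}\le12\sqrt T\,\frac{\Delta_t}{\Delta_{t+1}}\,(1+A_t+E_t).\tag{9}$$

*Step 3: summation.* First,
$$\sum_{t\le m}E_t\le T\int_1^\infty v^{-4/3}\,dv=3T.$$
In case (c), (7) gives $P_t\ge\beta_t/2$, so $q_{t+1}^2\le4TP_t$. In the other cases $q_{t+1}^2\le1+q_t^2/2$. Using $q_{t+1}^2\le T$ and $\Delta_t>1$, we obtain in every case
$$A_{t+1}^2\le1+\tfrac12A_t^2+4E_t+T\big(\Delta_{t+1}^{-4/3}-\Delta_t^{-4/3}\big).$$
Sum over $t<m$ and add $A_1^2=T\Delta_1^{-4/3}$. This gives $\sum_{t\le m}A_t^2\le2m+26T$. Since $A_t\le(1+A_t^2)/2$,
$$\sum_{t\le m}(1+A_t+E_t)\le3m+16T.\tag{10}$$
Next, (1) at $x^*$ with the subgradient $0$ gives $\Delta_1\le(\lambda_1+1)/2$. So by (5),
$$\sum_{t\le m}\log\frac{\Delta_t}{\Delta_{t+1}}\le\log\Delta_1\le T+2\log T\le2T.\tag{11}$$

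*Step 4: counting moves.* Let $J$ be the number of engine steps completed at any moment between the end of iteration $m$ and the next cut. Apply Corollary 7 with $s=S\sqrt T$, where $S=144C_1$. Use (9)–(11) and the inequality $\log_+(ab)\le\log a+b$ for $a\ge1$, $b>0$. We get
$$J\le C_1\Big(3T+S^2T+2T+\frac{12}S(3m+16T)\Big)\le\frac m4+C_2T,$$
where $C_2=C_1(5+S^2)+2$. In particular, the engine reaches its next proposal.

At least $m/2$ cuts have been inserted, so $J\ge m/2$. It follows that $m\le4C_2T$ and $J\le2C_2T$.

Take the largest $m$ with $\Delta_{m+1}>1$. Then iteration $m+1$ finds a $1$-minimizer. Apart from the initial call, there are four oracle calls per iteration and one per BFGS update. The number of moves is at most
$$2C_2T+1+4(m+1)+4T\le C_3T,\qquad C_3=18C_2+9.\qquad∎$$

**Proof of Theorem 1.** For $T=1,2,4,\dots$, execute Run$(T)$ from scratch for at most $C_3T$ moves, and keep the best point queried. Under the hypotheses of the theorem, the power of two in $[n,2n)$ is good. By Proposition 9, an $\varepsilon$-minimizer is queried within $4C_3n$ moves in total. Each move costs $O(d^2)$ operations.

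When $n<d$, we work in the span of the subgradients seen so far, as in [5]. All vectors lie in this span, enlarged by $\mathbf e$ for the engine. All matrices are fixed multiples of the identity on its orthogonal complement. The span has dimension $k=O(n)$, and we maintain an orthonormal basis by Gram–Schmidt. Each list has $O(k)$ entries, because its scores sum to at most $k+1$. A move then costs $O(dk+k^2)=O(dn)$ operations. ∎

## 5. The lower bound

We combine the nested-cube resisting oracle of Nemirovski and Yudin [10] with smoothing, in the spirit of Guzmán and Nemirovski [18].

Normalize as in Section 3, and rotate so that $H$ is diagonal. Let $n=\lceil N/16\rceil-1$. We may assume $n\ge1$. It suffices to construct an instance on which the first $n$ queries have error at least $2$.

For a convex function $\phi:\mathbb R^d\to\mathbb R$, the Moreau envelope is
$$F_\phi(w)=\min_v\big\{\phi(v)+\tfrac12\|v-w\|^2\big\}.$$
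It is convex and $I$-smooth. If $v$ attains the minimum, then $\nabla F_\phi(w)=w-v\in\partial\phi(v)$. Our instance is the $H$-smooth function $f(x)=F_\phi(H^{1/2}x)$. We describe queries in the coordinates $w=H^{1/2}x$.

**Scales.** Put $\omega_i=\lambda_i/(16n)^2$. Since $16n<N$, we have $\sum_i\log_+\omega_i>16n$. Choose an integer $S\ge1$ with $1024^S>\omega_1$, and define
$$\rho_s=4\sqrt n\,32^{S-s},\qquad G_s=\frac{\rho_s}{8n},\qquad U_s=\{i\le\min(n,d):\lambda_i\ge16n\rho_s^2\}.$$
For $s\le S$ we have $G_s\rho_s\ge2$.

An index $i\le\min(n,d)$ with $\omega_i\ge1$ belongs to exactly $1+\lfloor\log_{1024}\omega_i\rfloor$ of the sets $U_1,\dots,U_S$. If at least $n$ indices have $\omega_i\ge1$, then $\sum_{s\le S}|U_s|\ge n$. Otherwise this sum is at least $\frac17\sum_i\log_+\omega_i$, which also exceeds $n$.

**The adversary.** There are stages $s=1,\dots,S$, and stage $s$ lasts $|U_s|$ queries. If the algorithm stops early, we add arbitrary queries. Each stage has a center $c^s$, with $c^1=0$. The adversary builds a collection of convex functions of $v$, starting with the zero function.

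- At the start of stage $s$, it adds the *wall* $2G_s(\|v-c^s\|_\infty-4\rho_s)$.
- At the $j$-th query $w$ of the stage, it chooses the index $i\in U_s$ that maximizes $|w_i-c_i^s|$ among those not yet used in the stage. Let $\chi_i\in\{\pm1\}$ be the sign of $w_i-c_i^s$, chosen arbitrarily at zero. It adds the *piece*
$$G_s\big(\chi_i(v_i-c_i^s)+2\rho_s-4jG_s\big).$$
- At the end of the stage, it sets $c_i^{s+1}=c_i^s-3\chi_i\rho_s$ for $i\in U_s$, leaving the other coordinates unchanged.

Let $\phi_t$ be the maximum of the collection just after the piece for query $t$ is added. The adversary answers that query with the value and gradient of $F_{\phi_t}$. Let $\phi$ be the maximum of the final collection.

**Geometry.** Let $K_s=\{v:\|v-c^s\|_\infty<10\rho_s\}$. Since $3\rho_l+10\rho_{l+1}\le10\rho_l$ for every $l$, these cubes are nested. Every function added in stage $s$ is negative wherever $\|v-c^{s+1}\|_\infty<\rho_s$. It is therefore negative on $K_{s'}$ for all $s'>s$. Also $\|c^{s'}-c^s\|_\infty\le4\rho_s$ for $s'>s$.

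In particular, $w^*=c^{S+1}$ satisfies $\phi(w^*)=0$, so $F_\phi(w^*)=0=\min F_\phi$. At most $n$ coordinates of $w^*$ are nonzero, and each of them satisfies
$$|w_i^*|\le4\max\{\rho_s:i\in U_s\}\le\sqrt{\lambda_i/n}.$$
Thus the minimizer $H^{-1/2}w^*$ of $f$ has norm at most one.

**Consistency.** Let query $t$ be the $j$-th query of stage $s$, made at $w$, with chosen index $i$. Let $v$ minimize $\phi_t+\frac12\|\cdot-w\|^2$. We claim that
$$\phi(v)=\phi_t(v)\ge2.\tag{12}$$
Put $r=\|v-c^s\|_\infty$. Every function from a later stage $s'$ has value at $v$ at most
$$2G_{s'}\big(\|v-c^{s'}\|_\infty+\rho_{s'}\big)\le\tfrac1{16}G_s(r+5\rho_s).\tag{13}$$

Suppose first that $r\ge10\rho_s$. The wall of stage $s$ is then at least $G_s(r+2\rho_s)\ge2$ at $v$. This dominates (13) and every piece of stage $s$, so (12) holds.

Now suppose that $r<10\rho_s$, so $v$ lies in the open cube $K_s$. Functions from earlier stages are negative there, so $\phi_t$ is $2G_s$-Lipschitz near $v$. Hence $\|w-v\|\le2G_s$. The piece just added has value at $v$ at least
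$$G_s\big(|w_i-c_i^s|+2\rho_s-(4j+2)G_s\big).\tag{14}$$
By the choice of $i$, every later piece of the same stage has value at $v$ at most
$$G_s\big(|w_i-c_i^s|+2G_s+2\rho_s-4(j+1)G_s\big),$$
which equals (14). Since $j\le n$, the quantity (14) is at least $G_s(2\rho_s-6nG_s)\ge G_s\rho_s\ge2$. It also dominates (13), which is less than $\frac{15}{16}G_s\rho_s$. This proves (12).

Since $\phi\ge\phi_t$ everywhere, with equality at $v$, the point $v$ also minimizes $\phi+\frac12\|\cdot-w\|^2$. So $F_\phi$ and $F_{\phi_t}$ have the same value and gradient at $w$, and that value is at least $2$.

All answers are therefore consistent with $f$, and none of the first $n$ queries is a $1$-minimizer. At least $n+1\ge N/16$ calls are needed. This proves Theorem 2. ∎
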